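# Nearly Tight Bounds for Exploring Temporal Graphs Without Knowing the Future

Claude

*Autonomous unpublished manuscript*

**Abstract.** A connected temporal graph is a sequence of connected graphs, called snapshots, on one set of $n$ vertices. For snapshots of bounded degree, the best known exploration takes $O(n^{3/2}\sqrt{\log n})$ time steps and needs the whole sequence in advance. For an agent that cannot see the future, no subquadratic bound was known. We show that a randomized agent that sees each snapshot only when it appears can explore in $O(n\log^{5/2}n)$ time steps. The exponent $5/2$ is optimal: every such agent needs $\Omega(n\log^{5/2}n/(\log\log n)^2)$ time steps on some temporal graph with snapshots of maximum degree three.

The upper bound extends to $O(Dn\log^{5/2}n)$ for average temporal maximum degree $D$, which covers planar underlying graphs, and to $O(rn\log^{5/2}n)$ for $r$ automorphism orbits. We also show that two agents with the same program, inconsistent vertex labels and no knowledge of the future can meet in $O(n\log^2n)$ expected time steps in every connected temporal graph.

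## 1 Introduction

The links of a transport or communication network come and go while the network is in use. A temporal graph records this as a sequence of graphs on a fixed vertex set. An agent can traverse one edge of the current graph per time step.

We consider two tasks for such agents. The *temporal exploration problem* (TEXP) of Michail and Spirakis [19] asks one agent to visit every vertex. The *temporal rendezvous problem* (TRP) of Dogeas, Erlebach, Kammer, Meintrup and Moses [12] asks two agents to meet although they do not share vertex names.

If every snapshot is connected, exploration takes $\Theta(n^2)$ time steps in the worst case [13]. The hard instances have vertices of linear degree. A central question has been whether exploration becomes nearly linear when the degrees are bounded or the underlying graph is sparse [7, 8, 13, 17]. Dogeas et al. obtained almost linear time under a different assumption, namely that the temporal graph has few automorphism orbits.

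The known subquadratic bounds for these classes concern *clairvoyant* agents, which know all snapshots from the outset. That suits a timetable, but not a network whose links fail unexpectedly. We study *live* agents, which know only the past and the present, and determine their exploration time for bounded degree up to a factor of $O((\log\log n)^2)$.

### 1.1 Our Contributions

**Upper bounds.** Let $D$ be the average, over all vertices, of the largest degree that the vertex has in any snapshot. We give a live strategy that explores every connected temporal graph in $O(Dn\log^{5/2}n)$ time steps, in expectation and with high probability, without knowing $D$ (Theorem 8 and Corollary 9). The previous bound was $O(n^{3/2}\sqrt{D\log n})$, for a clairvoyant agent [8].

In particular, $O(n\log^{5/2}n)$ time steps suffice for snapshots of bounded degree and for planar or bounded-treewidth underlying graphs. The same theorem gives $O(rn\log^{5/2}n)$ for orbit number $r$. This improves the $O(rn^{1+\epsilon})$ bound of [12] and removes its need for clairvoyance.

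Dogeas et al. asked about the symmetric variant of TRP, in which both agents run the same program. We solve it with live agents in $O(n\log^2n)$ expected time steps, with no restriction on degrees (Theorem 10).

**Lower bound.** Every live strategy needs $\Omega(n\log^{5/2}n/(\log\log n)^2)$ time steps on some connected temporal graph with snapshots of maximum degree three (Theorem 14). For every fixed degree bound of at least three, the optimal live exploration time is therefore $n(\log n)^{5/2+o(1)}$.

**Scope.** The temporal graph is fixed before the agent tosses its coins, and the agent sees the whole current snapshot. The lower bound does not apply to clairvoyant agents. We count time steps only; a direct implementation of our exploration strategy needs exponential computation.

### 1.2 Technical Overview and Challenges

Euler tours of spanning trees reduce exploration to a game on $M$ *slots*. In each step the slots are put into an arbitrary cyclic order, and the agent stays or advances by one slot. We keep its position uniformly distributed. The difficulty is to stop it from returning to the same slots too often.

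We measure progress by the entropy of the agent's position given its history up to about $2^k$ steps ago. There are $J=\Theta(\log M)$ such *levels* $k$. If a return is likely, the corresponding conditional distribution has a high peak. Moving probability away from the peak then increases entropy at a rate proportional to its height (Lemma 3). Since entropy is at most $\ln M$, this cannot happen too often (Lemma 6).

All levels compete for the agent's single move. Letting them take turns would give each level speed $1/J$. Instead, each level adds a small bias to the probability of advancing. The biases form a martingale, so each can have size $1/\sqrt J$ before their sum leaves the permitted range. The main obstacle is that a level needs the sum to be in range along a whole arc of the cycle. We show that either the biases of much higher levels are nearly constant on such arcs, or some level can make a very large gain by itself (Lemmas 4 and 5).

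As a result, a constant fraction of the unvisited vertices is found in $O(MJ^{3/2})$ steps. We repeat this $O(\log n)$ times.

The lower bound shows that the factor $\sqrt J$ is essentially unavoidable. We repeatedly reverse blocks of a cycle at many scales, so that escaping from a block requires the agent's motion to correlate with certain Haar functions. By Bessel's inequality, the speed at most scales is then at most about $1/\sqrt J$. Reversals could themselves be used as transport. We prevent this with rare long jumps that make every displacement have mean zero, and which a live agent cannot foresee.

### 1.3 Related Work

**Exploration.** For bounded degree, the clairvoyant upper bound went from $O(n^2/\log n)$ [15] to $O(n^{7/4})$ [14] and then to $O(n^{3/2}\sqrt{\log n})$ [8]. For bounded treewidth, $O(n^{4/3}\log^{5/2}n)$ is known [2]. There are lower bounds of $\Omega(n\log n)$ for planar underlying graphs of bounded degree [1, 13], and of $\Omega(\Delta n(1+\log(n/\Delta)))$ for underlying degree $\Delta$ [9].

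Kammer, Kiefer and Meintrup [17] replace orbits by the $q\le r$ fibers of the two-dimensional Weisfeiler–Leman coloring. Their clairvoyant bounds for the individual fibers sum to $O(qn\log^3n)$. Like us, they count repeated visits of a walk with uniform marginals.

**Live agents.** Worst-case results come from random walks on dynamic graphs [5, 20, 21], which explore in $O(n^2\log n)$ expected steps. These walks use only local information, and they need $\Omega(n^2)$ steps already on a static cycle. Faster live exploration was known for independently sampled snapshots of a sparse graph [13]. With unbounded degree, live agents need $\Omega(n^2)$ steps even for independently sampled snapshots [7].

**Other related work.** Agents circulating on an Euler tour appear in [18]. Using memory to turn diffusive into directed motion is the idea behind lifted Markov chains [11], and flow arguments like Lemma 1 are used in that area [4]. Our geometrically spaced checkpoints resemble those of [10]. The last part of the lower bound adapts the first-meeting argument from the hunter and rabbit game [3, 6].

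## 2 Preliminaries

**Basic terminology.** A *connected temporal graph* is a sequence $\mathcal G=(G_1,G_2,\dots)$ of connected undirected graphs on a set $V$ of $n$ vertices. We assume that $n$ exceeds a suitable constant. In time step $t$ an agent waits or traverses one edge of $G_t$. The *underlying graph* is the union of the snapshots, and the *average temporal maximum degree* [8] is $D=\frac1n\sum_v\max_t\deg_{G_t}(v)$. The *orbit number* [12] is the number of orbits of the group of permutations of $V$ that are automorphisms of every snapshot.

We write $\log$ for the binary logarithm. Entropy $H$ is measured with natural logarithms. We use the conventions $0/0=0$ and $0\ln0=0$.

**Live strategies.** A live agent knows $V$. Its action in step $t$ may depend on $G_1,\dots,G_t$, on its earlier positions and on its coins. The sequence $\mathcal G$ may depend on the strategy but not on the coins. Randomization is necessary: an adversary can simulate a deterministic agent and always present a path on which one fixed vertex is at distance at least two from the agent.

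**Symmetric rendezvous.** Two live agents start simultaneously at arbitrary vertices and run the same program with independent coins. Each sees the snapshots under its own fixed, adversarially chosen vertex labeling. They cannot see each other or communicate. They meet when they occupy the same vertex after the same time step.

The following lemma is a live counterpart of the fact that the set of reachable vertices grows in every step.

**Lemma 1 (Spreading).** *Let $G$ be a connected graph with positive integer vertex weights $\pi$, and let $1\le b<\pi(V)$ be an integer. If the agent's position has distribution $\mu\le\pi/b$, then one randomized step in $G$ can produce a distribution $\mu'\le\pi/(b+1)$.*

*Proof.* By the max-flow min-cut theorem, it suffices to show $(b+1)\mu(A)\le\pi(N[A])$ for every nonempty $A\subseteq V$, where $N[A]$ is the closed neighborhood. This is clear for $A=V$. Otherwise connectivity gives $\pi(N[A])\ge\pi(A)+1\ge b\mu(A)+\mu(A)$. ∎

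Thus a live agent can get from any vertex to a distribution bounded by $\pi/b$ in $b-1$ steps. After $\pi(V)-1$ steps, its distribution is exactly $\pi/\pi(V)$.

## 3 Entropy Utilities

This section analyzes a single step on the cycle $\mathbb Z_M$, whose elements we call *slots*. The arc $[u,v]$ consists of $u,u+1,\dots,v$, and $[u,v)$ omits $v$. If $h\ge M-1$, then $[u,u+h]$ is the whole cycle. Throughout, $J$ is an integer exceeding a sufficiently large absolute constant.

Let $W$ be a uniformly random slot. Let $C_0,\dots,C_J$ be random variables with finitely many values, such that $C_{k+1}$ is a function of $C_k$ and $C_J$ is constant. A value of $C_k$ is a *class of level $k$*. The classes form a tree with its root at level $J$. For a class $C$ of level $k$ with parent $P$, put
$$m_C(w)=\Pr[C_k=C,\ W=w],\qquad \rho_C(w)=m_C(w)/m_P(w),$$
where $m_{\rm root}\equiv1/M$. Define $I_k=H(W\mid C_{k+1})-H(W\mid C_k)$. These numbers are nonnegative and sum to at most $\ln M$.

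A *move* is specified by biases $\delta_C(w)$ for the non-root classes, such that
$$\sum_{C\text{ child of }P}m_C(w)\delta_C(w)=0\quad\text{for all }P,w.\tag{1}$$
Set $p_{\rm root}\equiv1/2$ and $p_C=p_P+\delta_C$. We require all these values to lie in $[0,1]$. The new position $W'$ is $W+1$ with probability $p_{C_0}(W)$, and $W$ otherwise.

By (1), the probability of advancing given $C_k=C$ and $W=w$ is $p_C(w)$. In particular, $W'$ is uniform. The *gain* $g_k$ is the decrease of $I_k$ when $W$ is replaced by $W'$. The *total gain* is
$$\Gamma=\sum_{k<J}2^kg_k.$$

Gains come from arcs along which a class changes its share of its parent. An *$\eta$-slope* of $C$ is an arc $[u,v]$ with $u\ne v$ and $m_C(u)>0$ such that

- $m_C(w)/m_C(u)\in[1/2,2]$ for all $w\in[u,v)$,
- $m_P(w)/m_P(u)\in[1/2,2]$ for all $w\in[u,v]$, and
- $|\ln(\rho_C(v)/\rho_C(u))|\ge\eta$, where the value $\infty$ is allowed.

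The end with the larger $\rho_C$ is the *top* and the other is the *bottom*. The slope is *falling* if $u$ is its top, and *rising* otherwise. It *covers* the slots of $[u,v)$.

We find slopes by scanning. Let $A=A_k$ be a class of level $k$ with ancestors $A_{k+1},\dots,A_J$, and let $m_A(u)>0$. Fix positive *tolerances* $\eta_k,\dots,\eta_{J-1}$ with sum at most $1/2$. The *scan* for $A$ from $u$ inspects $u+1,u+2,\dots$ and stops at the first $v$ such that $|\ln(\rho_{A_i}(v)/\rho_{A_i}(u))|\ge\eta_i$ for some $i$. It *stops at level $i$* for the largest such $i$.

**Lemma 2.** *Every slot $w$ that the scan passes without stopping has $m_A(w)\ge m_A(u)/2$. If the scan stops at $v$ at level $i$, then $[u,v]$ is an $\eta_i$-slope of $A_i$.*

*Proof.* We have $m_{A_j}=\frac1M\prod_{l=j}^{J-1}\rho_{A_l}$. Before the scan stops, each such product is within a factor $e^{1/2}<2$ of its value at $u$. For $j>i$ this also holds at $v$. ∎

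A *packing* at level $k$ is a finite family of slopes of level-$k$ classes that are all falling or all rising. Each slope $S$ has a weight $y_S>0$, and the slopes of $C$ that cover $w$ must have total weight at most $m_C(w)$.

Given a packing and a *speed* $0<\varepsilon\le1/512$, let $F_C(w)$ be $\varepsilon$ times this total weight, negated if the slopes are rising. Let $\bar F_P$ be the sum of $F_C$ over the children of $P$, and put
$$\delta_C=\frac{F_C}{m_C}-\frac{\bar F_P}{m_P}.\tag{2}$$
These biases satisfy (1), and both fractions have absolute value at most $\varepsilon$. The next lemma bounds the resulting gain. It makes no assumption on what the lower levels do.

**Lemma 3.** *Consider a move whose level-$k$ biases are given by (2). Suppose that each $S$ in the packing is an $\eta_S$-slope with $512\varepsilon\le\eta_S\le1$, and that the parent $P$ of its class has $1/4\le p_P\le3/4$ on the whole arc $S$. Then*
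$$g_k\ge\frac\varepsilon2\sum_S\eta_Sy_S.$$
*In particular, the empty packing gives $g_k\ge0$.*

*Proof.* For a nonnegative vector $x$ with coordinate sum $|x|$, let $\Phi(x)=\sum_Cx_C\ln(x_C/|x|)$. This function is homogeneous and, by the log-sum inequality, subadditive. We have
$$I_k=H(C_k\mid C_{k+1})+\sum_P\sum_w\Phi\big((m_C(w))_{C\text{ child of }P}\big).$$
The first term does not change, so we can treat each parent $P$ separately. Write $\rho(w)$ for the vector of the $\rho_C(w)$. Put
$$a=(1-p_P)m_P+\bar F_P,\qquad b=m_P-a.$$
Both functions are nonnegative, and $a\ge m_P/8$ on every slope. The mass of $C$ that advances from $w$ is $b(w)\rho_C(w)+F_C(w)$. Its new mass at $w$ is therefore $x_C(w)+b(w-1)\rho_C(w-1)$, where
$$x_C(w)=a(w)\rho_C(w)+F_C(w-1)-F_C(w).$$
Thus $x$ arises from $a\rho$ by transferring, for each slope $S$, mass $\varepsilon y_S$ of its class from its top to its bottom.

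We first bound these transfers. Let $S=[u,v]$ be a slope of $C$, let $\rho^*$ be the value of $\rho_C$ at its top, and let $w$ be one of its ends. All slopes have the same direction. Hence those for which $w$ plays the same role as for $S$, top or bottom, all cover one slot of $[u,v)$, namely $u$ or $v-1$. Their total weight is at most $2m_C(u)\le4\rho^*m_P(w)$ for the class $C$. Summed over all children of $P$, it is at most $2m_P(u)\le4m_P(w)$.

Put $\gamma=32\varepsilon$. It follows that everywhere
$$x_C\ge(1-\gamma)a\rho_C\ge0,\qquad(1-\gamma)a\le|x|\le(1+\gamma)a,$$
and that $x_C\le(e^{-\eta_S}+\gamma)\rho^*a$ at the bottom of $S$. Hence $\tilde\rho=x/|x|$ satisfies
$$\ln\frac{\tilde\rho_C(\text{top of }S)}{\tilde\rho_C(\text{bottom of }S)}\ge\eta_S+\ln\frac{(1-\gamma)^2}{(1+\gamma)(1+3\gamma)}\ge\eta_S-8\gamma\ge\frac{\eta_S}2.\tag{3}$$

By subadditivity and homogeneity, the contribution of $P$ to $g_k$ is at least $\sum_w\big[\Phi(a(w)\rho(w))-\Phi(x(w))\big]$. Gibbs' inequality gives $\Phi(a\rho)\ge\sum_Ca\rho_C\ln\tilde\rho_C$. The contribution is therefore at least
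$$\sum_{w,C}\big(a(w)\rho_C(w)-x_C(w)\big)\ln\tilde\rho_C(w).$$
This is the sum, over the slopes $S$ of children of $P$, of $\varepsilon y_S$ times the left side of (3). ∎

Next we show that a class which varies much faster than its level suggests offers a large gain. Let $L=\lceil12\log J\rceil$. For $L\le k<J$, call the outcome *$k$-rough* if the scan for $C_k$ from $W$, with all tolerances equal to $J^{-3}$, stops within $2^{k-L}$ slots.

**Lemma 4.** *If $\Pr[k\text{-rough}]\ge J^{-2}$ for some $k$, then there is a move with all gains nonnegative and $\Gamma\ge J^2$.*

*Proof.* Put $h=2^{k-L}$. For each level-$k$ class $A$ and each slot $u$ whose scan stops within $h$ slots, take the resulting slope with weight $m_A(u)/(2h)$. A slot $w$ is covered by at most $h$ slopes arising from $A$. By Lemma 2, their total weight is at most $m_A(w)$. So the slopes of any one level and direction form a packing.

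The total weight is at least $J^{-2}/(2h)$. Thus one of these packings, at a level $i\ge k$, has weight at least $J^{-3}/(4h)$. Use it with speed $J^{-3}/512$, and use empty packings at all other levels. Lemma 3 gives $\Gamma\ge2^kJ^{-9}/(4096h)\ge J^3/4096\ge J^2$. ∎

We can now serve all levels in one move. For an event $\mathcal E$, define
$$q_k(\mathcal E)=\sum_{A\text{ of level }k}\max_w\Pr[C_k=A,\ W=w,\ \mathcal E].$$
This bounds the probability that $\mathcal E$ occurs and $W$ equals any given slot-valued function of $C_k$.

**Lemma 5 (One step).** *There are a move with all gains nonnegative and an event $\mathcal E$, determined by $(C_0,W)$, such that*
$$\Pr[\text{not }\mathcal E]\le\frac1{16}+\frac\Gamma{J^2},\qquad\sum_{k<J}2^kq_k(\mathcal E)\le2J+\frac{2^{J+1}}M+O(\sqrt J\,\Gamma).$$

*Proof.* If some move with nonnegative gains has $\Gamma\ge J^2$, take it with $\mathcal E=\emptyset$. Assume from now on that there is none. By Lemma 4, the outcome is rough at some level with probability at most $1/J$.

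*The move.* Let $\varepsilon=1/(100\sqrt J)$ and $\eta(d)=1/(8(d+1)^2)$. In scans for a class $A$ of level $k$, the tolerance at level $k+d$ is $\eta(d)$ if $d<L$, and $J^{-3}$ otherwise. A pair $(A,u)$ with $m_A(u)>0$ has *type $d$* if the scan stops within $2^k$ slots at level $k+d$. It is *flat* if the scan does not stop within $2^k$ slots.

We define the packings for $i=J-1,\dots,0$ in this order. For a class $P$ of level $i+1$, the function $p_P$ is then already known. Call $u$ *safe for $P$* if $1/4\le p_P\le3/4$ on $[u,u+2^i]$.

For each $d<L$ and each class $A$ of level $i-d$, consider the slots $u$ such that $(A,u)$ has type $d$ and $u$ is safe for the level-$(i+1)$ ancestor of $A$. If there are none, put $\mu_{A,d}=0$. Otherwise choose one that maximizes $m_A(u)$, call this maximum $\mu_{A,d}$, and take the slope found by its scan with weight $\eta(d)\mu_{A,d}$.

By Lemma 2, the chosen slopes of a level-$i$ class $C$ that cover $w$ have total weight at most $2m_C(w)\sum_d\eta(d)\le m_C(w)$. Keep either the falling or the rising slopes, whichever have the larger $\sum\eta_Sy_S$, and define the biases by (2).

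A bias is nonzero only where $p_P\in[1/4,3/4]$, so all probabilities stay in $[0,1]$. Also $\eta(d)\ge1/(8L^2)\ge512\varepsilon$ for $d<L$. Let $Y_i$ be the total weight kept at level $i$. Lemma 3 and the assumption $\Gamma<J^2$ give
$$g_i\ge\frac\varepsilon4\sum_{d<L}\eta(d)^2\sum_{A\text{ of level }i-d}\mu_{A,d},\qquad\varepsilon Y_i\le16L^2g_i\le16L^2J^22^{-i}.\tag{4}$$

*The event.* Let $\mathcal E$ be the event that the outcome is rough at no level and that $W$ is safe for each of $C_1,\dots,C_J$.

By (1), the variables $\delta_{C_{J-1}}(W),\dots,\delta_{C_0}(W)$ are martingale differences, and they are bounded by $2\varepsilon$. By Kolmogorov's inequality, all their partial sums have absolute value at most $1/8$, except with probability $256\varepsilon^2J<0.03$.

To extend this from the slot $W$ to arcs, fix a level $j\ge L$ and put $h=2^{j-L}$. For a level-$j$ class $C$, let $V_C(u)=\sum_{l=1}^h|F_C(u+l)-F_C(u+l-1)|$. Each slope has two ends, so (4) gives
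$$\mathbb E\left[\frac{V_{C_j}(W)}{m_{C_j}(W)}\right]\le\sum_{C,u}V_C(u)\le2h\varepsilon Y_j\le J^{-9}.$$
The same bound holds for the variation of $\bar F_{C_{j+1}}$ divided by $m_{C_{j+1}}(W)$. By Markov's inequality, all these ratios are at most $J^{-2}$, for all $j$, except with probability $2J^{-6}$.

Suppose that none of these exceptions occurs and that the outcome is not rough. On $[W,W+2^{j-L}]$, the functions $m_{C_j}$ and $m_{C_{j+1}}$ stay within a factor $\exp(J^{-2})$ of their values at $W$. Each fraction in (2) therefore differs from its value at $W$ by at most $J^{-2}+2\varepsilon J^{-2}$. So $\delta_{C_j}$ differs from its value at $W$ by at most $4J^{-2}$.

Now let $w\in[W,W+2^i]$. Use this estimate for the levels $j\ge i+L$, and use $|\delta_{C_j}|\le2\varepsilon$ for $i<j<i+L$. We obtain
$$|p_{C_{i+1}}(w)-1/2|\le1/8+4/J+2\varepsilon L\le1/4.$$
Thus $\mathcal E$ fails with probability at most $1/J+0.03+2J^{-6}\le1/16$.

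*The bound on $q_k$.* Suppose that $\Pr[C_k=A,W=u,\mathcal E]>0$. Then $(A,u)$ does not have a type $d\ge L$, since that would make the outcome $(k+L)$-rough. If it has type $d<L$, then $u$ is safe for the relevant ancestor, so $m_A(u)\le\mu_{A,d}$. If it is flat, Lemma 2 gives $m_A(u)\le2\Pr[C_k=A]/\min(2^k,M)$. With (4), we get
$$q_k(\mathcal E)\le\frac2{2^k}+\frac2M+\frac4\varepsilon\sum_{d<\min(L,J-k)}\frac{g_{k+d}}{\eta(d)^2}.$$
Multiply by $2^k$ and sum over $k$. The lemma follows because $\sum_d2^{-d}\eta(d)^{-2}$ converges. ∎

## 4 Upper Bounds for TEXP

We first consider the following *cycle game*. A token starts at a uniformly random one of $M$ slots, where $M$ is sufficiently large. Before each step, a cyclic order of the slots is revealed. The token then stays or advances to its successor in that order. The sequence of orders is arbitrary, but independent of the token's coins.

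Choose $J$ such that $T=2^J$ satisfies $MJ^{3/2}\le T\le2MJ^{3/2}$. Let $W_t$ be the position after $t$ steps. Let $\mathcal H_a=(W_0,\dots,W_a)$ be the history up to time $a$, which is empty for $a<0$. Let $a_k(t)$ be the unique multiple of $2^k$ with
$$2^k\le t-a_k(t)<2^{k+1}.$$
For $0\le t<T$, we have $t-1=a_0(t)>a_1(t)>\dots>a_J(t)$, and $a_J(t)<0$.

To move from $W_t$ to $W_{t+1}$, the token identifies the slots with $\mathbb Z_M$ by the current order. It then applies Lemma 5 with $W=W_t$ and $C_k=\mathcal H_{a_k(t)}$. The joint distribution of these variables is determined by the earlier orders, so no knowledge of the future is needed. Every $W_t$ is uniform. We write $I_k(t)$, $g_k(t)$, $\Gamma(t)$ and $\mathcal E_t$ for the objects belonging to this step.

The next lemma says that all levels together share a single entropy budget.

**Lemma 6.** $\sum_{t<T}\Gamma(t)\le3T\ln M$.

*Proof.* Write $h(a,t)=H(W_t\mid\mathcal H_a)$. Fix $1\le k<J$, put $\ell=2^k$, and let $b$ range over $0,\ell,\dots,T-\ell$. For $b\le t<b+\ell$ we have $a_k(t)=b-\ell$, and hence
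$$h(b-\ell,t+1)-h(b-\ell,t)=\sum_{i\ge k}g_i(t)\ge g_k(t).$$
Summing over $t$ gives
$$\sum_tg_k(t)\le\sum_b\big[h(b-\ell,b+\ell)-h(b-\ell,b)\big]\le\sum_b\big[h(b-\ell,b+\ell)-h(b,b+\ell)\big].$$
The second inequality shifts the index of the subtracted terms and uses $h(-\ell,0)=\ln M\ge h(T-\ell,T)$.

For $b+\ell/2\le t<b+\ell$ we have $a_{k-1}(t)=b$, so $h(b-\ell,t)-h(b,t)=I_{k-1}(t)$. Since $g_{k-1}\ge0$, this difference does not increase up to time $b+\ell$. The last bracket above is therefore at most the average of $I_{k-1}(t)$ over these $\ell/2$ times. Consequently $2^k\sum_tg_k(t)\le2\sum_tI_{k-1}(t)$.

Summing over $k\ge1$ gives at most $2T\ln M$. Finally, $g_0(t)\le I_0(t)\le\ln M$. ∎

Small total gain means few returns, and few returns mean many distinct slots.

**Lemma 7.** *There is an absolute constant $\alpha\in(0,1)$ with the following property. For every set $U$ of at least $M/4$ slots, the expected number of slots of $U$ that the token visits in its $T=O(M\log^{3/2}M)$ steps is at least $\alpha M$.*

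*Proof.* For $x\in U$, let $Z_x$ count the times $t<T$ at which $W_t=x$ and $\mathcal E_t$ holds. Lemmas 5 and 6, together with $\ln M\le J$, give
$$\mathbb E\sum_xZ_x\ge T/4-T/16-3T/J\ge T/8.$$

Every $0\le s<t$ satisfies $a_{k+1}(t)<s\le a_k(t)$ for some $k<J$, and then $W_s$ is a function of $\mathcal H_{a_k(t)}$. For each $k$ there are at most $2^{k+1}$ such $s$. Using Lemmas 5 and 6 again,
$$\mathbb E\sum_xZ_x^2\le T+2\sum_{s<t<T}\Pr[W_s=W_t,\mathcal E_t]\le T+4\sum_t\sum_k2^kq_k(\mathcal E_t)=O(TJ^{3/2}).$$

By the Cauchy–Schwarz inequality, the expected number of $x$ with $Z_x>0$ is at least $(\mathbb E\sum Z_x)^2/\mathbb E\sum Z_x^2=\Omega(T/J^{3/2})=\Omega(M)$. ∎

We return to temporal graphs. A *tree rule* selects a spanning tree $T_t$ of $G_t$ as a function of $G_1,\dots,G_t$. Its *load* on $\mathcal G$ is $N=\sum_v\max_t\deg_{T_t}(v)$, so $n\le N\le n^2$. In the next proof, extra slots at the unvisited vertices turn the average guarantee of Lemma 7 into progress on those vertices.

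**Theorem 8.** *For every tree rule there is a live strategy that explores every connected temporal graph, from any start vertex, in $O(N\log^{5/2}n)$ time steps, where $N$ is the load. The bound holds in expectation and with probability at least $1-1/n$. The strategy need not know $N$.*

*Proof.* Let $\pi_t(v)$ be the largest degree of $v$ in $T_1,\dots,T_t$, with $\pi_0\equiv1$. The agent works in rounds. Consider a round that starts after step $s$ with a nonempty set $X$ of unvisited vertices, and put $\Pi=\pi_s(V)$. Create $M=4\Pi$ slots:

- $\pi_s(v)$ *base* slots at each vertex $v$;
- $\lceil\Pi/|X|\rceil$ *marked* slots at each vertex of $X$, between $\Pi$ and $2\Pi$ in total;
- the remaining slots, at least $\Pi$ of them, as *spare* slots at one arbitrary vertex.

Using Lemma 1 with the numbers of slots as weights, the agent reaches a uniformly random slot in $M-1$ steps. It then simulates the cycle game.

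Before step $t$ of the temporal graph, relocate spare slots and turn them into base slots until each $v$ has $\pi_t(v)$ base slots. A closed tour that traverses each edge of $T_t$ twice visits $v$ exactly $\deg_{T_t}(v)$ times. Divide the slots at $v$ into nonempty groups, one for each visit, and list all slots in tour order. In this cyclic order, consecutive slots lie at equal or adjacent vertices. So the agent can follow the token.

If the token's own slot is relocated, or if $\pi_t(V)>(1+\alpha)\Pi$, the agent waits until the scheduled end of the round. A round lasts $O(\Pi\log^{3/2}n)$ steps. Call it *calm* if $\pi_t(V)\le(1+\alpha)\Pi$ throughout. The round boundaries, and which rounds are calm, depend only on $\mathcal G$.

In a calm round at most $\alpha\Pi$ slots are relocated. Each holds the token at that moment with probability $1/M$. Hence the simulation is abandoned with probability at most $\alpha/4$. By Lemma 7, the agent visits at least $\alpha M/2$ marked slots in expectation. There are at most $M/2$ marked slots, divided equally among $X$. So in expectation the agent visits at least an $\alpha$-fraction of $X$.

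After $j$ calm rounds, a vertex therefore remains unvisited with probability at most $n(1-\alpha)^j$. Thus $O(\log n)$ calm rounds suffice, in expectation and with probability at least $1-1/n$. Every other round multiplies $\Pi$ by more than $1+\alpha$, so those rounds take $O(N\log^{3/2}n)$ steps in total. ∎

Different tree rules give the announced bounds.

**Corollary 9.** *A live agent can explore a connected temporal graph within the following numbers of time steps, in expectation and with probability at least $1-1/n$:*

1. *$O(Dn\log^{5/2}n)$ for average temporal maximum degree $D$. This is $O(n\log^{5/2}n)$ if the snapshots have bounded degree, or if the underlying graph has bounded average degree.*
2. *$O(rn\log^{5/2}n)$ for orbit number $r$.*
3. *$O(n\log^{5/2}n)$ without any restriction, if it may traverse two edges per time step.*

*Proof.* For (1), every tree rule has load at most $Dn$.

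For (2), let $O_t(v)$ be the orbit of $v$ under the common automorphisms of $G_1,\dots,G_t$. Average a spanning tree of $G_t$ over these automorphisms. This gives a point of the spanning tree polytope in which $v$ has degree at most $2n/|O_t(v)|$. Singh and Lau [22] show that if a point of this polytope obeys integer degree bounds, then some spanning tree exceeds each bound by at most one. So we can choose $T_t$ with degrees at most $2n/|O_t(v)|+2$. Since $O_t(v)$ contains the orbit of $v$ in $\mathcal G$, the load is at most $2rn+2n$.

For (3), apply Theorem 8 to the squares of the snapshots. The square of a connected graph has a spanning tree of maximum degree at most three [14]. ∎

In particular, exploring walks of these lengths exist, so the bounds also hold for deterministic clairvoyant agents.

## 5 Upper Bound for TRP

For rendezvous, the positions need not stay uniform, because concentrating both agents on few vertices does no harm. Lemma 1 is therefore enough, and degrees play no role.

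**Theorem 10.** *In every connected temporal graph, two live agents can solve symmetric rendezvous in $O(n\log^2n)$ expected time steps.*

*Proof.* Use Lemma 1 with $\pi\equiv1$. Among the feasible joint distributions of the old and new position, always choose the one of minimum Euclidean norm. This choice is unique and hence independent of the vertex labels.

A round starts with $n-1$ steps that make the two positions uniform and independent. It continues with blocks $l=1,\dots,n-1$. Let $b_l$ be the largest power of two dividing $l$. In block $l$, an agent spreads afresh from its current vertex for $b_l-1$ steps and then waits for one step. Both agents use the same transition matrix $K_l$ for the block, and its entries are at most $1/b_l$. A round takes $O(n\log n)$ steps.

Let $X_i$ and $Y_i$ be the two positions after $i$ blocks. They form independent copies of one Markov chain, with marginals $\mu_i$. Put $Z_i=\mathbf 1[X_i=Y_i]/\mu_i(X_i)$. Then $\mathbb EZ_i=1$ and $\mathbb EZ_i^2\le n$. For $i<j$,
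$$\mathbb E[Z_iZ_j]=\chi(i,j):=\sum_{u,w}\frac{\Pr[X_i=u,X_j=w]^2}{\mu_i(u)\mu_j(w)}.$$

Choose $l$ with $i<l\le j$ and $b_l>(j-i)/2$. The pair $(X_i,X_j)$ is obtained from $(X_{l-1},X_l)$ by independently running the chain backward from the first entry and forward from the second. The same operation maps the product of the marginals to the product of the marginals. By the Cauchy–Schwarz inequality, a sum $\sum_zp(z)^2/q(z)$ does not increase when one stochastic matrix is applied to both $p$ and $q$. Hence
$$\chi(i,j)\le\chi(l-1,l)=\sum_{u,w}\frac{\mu_{l-1}(u)K_l(u,w)^2}{\mu_l(w)}\le\frac n{b_l}\le\frac{2n}{j-i}.$$

So $Z=\sum_{i<n}Z_i$ has $\mathbb EZ=n$ and $\mathbb EZ^2=O(n^2\log n)$. Whatever happened earlier, the agents meet in the round with probability at least $(\mathbb EZ)^2/\mathbb EZ^2=\Omega(1/\log n)$. ∎

## 6 Lower Bound for TEXP

We construct a random temporal graph on which every live strategy is slow. The notation of this section is independent of the previous ones.

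**Parameters.** Let $B$ be a power of two with $\log^5n\le B<2\log^5n$. Put
$$J=\lfloor\log_B\sqrt n\rfloor,\qquad L_j=B^j,\qquad m=L_J,\qquad\lambda=\lfloor n/(2m)\rfloor,\qquad\kappa=\lceil2\log J\rceil.$$
Let $R$ be the largest power of two with $2(64R)^2\kappa\le J/64$, and let $\Lambda=128R$. Then $J=\Theta(\log n/\log\log n)$ and $R=\Theta(\sqrt{J/\log J})$.

**Snapshots.** Form $m$ disjoint paths of $\lambda$ vertices each, called *segments*. The remaining vertices, at least $n/2$ of them, are *targets*. Every segment and every target has a *position* in $\mathbb Z_m$, with exactly one segment at each position. The segments are joined into a cycle in the order of their positions. The targets at one position form a path that hangs from the first vertex of the segment there. Each snapshot is connected and has maximum degree at most three. The initial positions are arbitrary, and the agent starts on a segment.

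**Updates.** A *$j$-block* is a set of positions $\{iL_j,\dots,(i+1)L_j-1\}$. The *$j$-digit* of a position $x$ is $\lfloor x/L_{j-1}\rfloor\bmod B$.

Time is divided into *ticks* $t=0,1,\dots$ of $\lambda$ steps each, and the graph is constant during a tick. Before tick $t$, we perform a *$j$-update* for every level $j\in\{1,\dots,J\}$ such that $L_j/32$ divides $t$, in increasing order of $j$. A $j$-update uses a permutation $\psi$ of $\{0,\dots,B-1\}$:

- If $RL_j$ does not divide $t$, the update is a *reflection*, with $\psi(a)=B-1-a$.
- Otherwise it is a *rotation*, and $\psi$ is a uniformly random cyclic shift. All segments use one shift, and each target uses an independent shift of its own.

The update also draws one *threshold* $\theta$ uniformly from $[0,1]$. A segment or target with $j$-digit $a$ is displaced by
$$dL_{j-1}-\operatorname{sgn}(d)\,\Lambda L_j\cdot\mathbf 1\!\left[\theta<\frac{|d|}{B\Lambda}\right],\qquad\text{where }d=\psi(a)-a.\tag{5}$$

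This displacement has mean zero over $\theta$, and its absolute value is at most $\Lambda L_j$. It changes the $j$-digit to $\psi(a)$ and preserves the lower digits. For fixed $\psi$ and $\theta$, it is a bijection of $\mathbb Z_m$. If $\theta\ge1/\Lambda$, it preserves every $j$-block.

Call the thresholds and the shifts of the segments the *public randomness*. Given the public randomness, the targets follow independent Markov chains with doubly stochastic transitions.

**Windows.** Split the ticks into consecutive *$j$-epochs* of length $RL_j$, and group these in pairs into *$j$-windows*. An epoch runs from the beginning of its first tick until just before the next $j$-rotation. Updates of levels above $j$ occur only between $j$-windows. A $j$-window is *tame* if the $64R$ $j$-updates performed before its ticks all have $\theta\ge1/\Lambda$.

A *phase* consists of $K=\lfloor J/2048\rfloor$ consecutive $J$-windows. We consider the first $\lfloor(\log n)/4\rfloor$ phases. They contain $T=\Theta(mRJ\log n)\le\sqrt n\log^3n$ ticks.

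**Offsets.** Give the vertices of the segment at position $x$ the coordinates $x,x+1/\lambda,\dots,x+(\lambda-1)/\lambda$, and give the targets there the coordinate $x$. A $j$-block then corresponds to a real interval of length $L_j$. The *offset* of a vertex or position is its coordinate minus the midpoint of that interval.

Within a $j$-epoch, let the sign $\sigma$ start at $+1$ and change at each $j$-reflection. A target or the agent is *disturbed* in the epoch if the sum of $\sigma$ times its displacement, over some consecutive run of the updates of levels below $j$, has absolute value at least $L_j/32$.

The first lemma says that the updates give almost no transport.

**Lemma 11.**

1. *In an epoch of a tame $j$-window, consider an undisturbed target or agent. Up to and including any move that takes it out of its current $j$-block, the updates change $\sigma$ times its offset from that block's midpoint by at most $L_j/16$ in total.*
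2. *With probability $1-o(1)$, a live agent is never disturbed.*
3. *With probability $1-o(1)$, the public randomness is* regular *in the following sense. Conditional on it, a target started at any position in any tick is disturbed during the rest of the current $j$-epoch with probability at most $n^{-2}$, for every $j$.*

*Proof.* In a tame window, a $j$-reflection negates the offset up to an error of $L_{j-1}$. These errors total at most $32RL_{j-1}\le L_j/32$ per epoch. The lower levels contribute less than $L_j/32$. This proves (1).

A live agent chooses its vertex before the next thresholds are revealed. So its signed displacements, like those of a target, are martingale differences. Within a $j$-epoch, the squares of their bounds sum to at most
$$\sum_{i<j}\frac{32RL_j}{L_i}(\Lambda L_i)^2\le\frac{64R\Lambda^2L_j^2}B=O(L_j^2/\log^3n).$$
By the maximal form of Azuma's inequality, a disturbance has probability at most $n^{-10}$. A union bound gives (2). Markov's inequality and a union bound over at most $n^2$ choices of level, tick and position give (3). ∎

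Let $w=(w_t)_{t<T}$ be a sequence of positions. A $j$-window *confines* $w$ if it is tame and all $w_t$ in it lie in one $j$-block, with offsets of absolute value at most $13L_j/32+1$. A tick is *exposed* if it lies in the first epoch of at least $J/64$ confining windows. We call $w$ *poor* if, in each $J$-window, at most a fraction $2/J^2$ of the ticks are not exposed. These notions depend only on $w$ and the public randomness.

**Lemma 12.** *Let $w_t$ be the position of a live agent at the beginning of tick $t$. With probability $1-o(1)$, the sequence $w$ is poor.*

*Proof.* Let $v_t\in[-1,1]$ be the net change of the agent's coordinate caused by its own walking in tick $t$. Split the ticks into consecutive *$j$-periods* of length $L_j/16$. The sign $\sigma$ of level $j$ is $+1$ on the first half of a period $P$ and $-1$ on the second. Put $h_P=\sum_{t\in P}\sigma v_t$.

Over all levels and periods, these sign patterns are distinct Haar functions, and hence orthogonal. For every window $I$, Bessel's inequality gives
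$$\sum_{P\subseteq I}h_P^2/|P|\le|I|.$$

Call a $j$-window $I'$ *fast* if its $j$-periods have $\sum|h_P|>L_j/32$. By the Cauchy–Schwarz inequality, they then have $\sum h_P^2/|P|\ge|I'|/A$, where $A=(64R)^2$. So the fast windows contained in any window $I$ have total length at most $A|I|$. At most half of the ticks of $I$ can therefore lie in $2A$ or more of them.

We iterate this as in the John–Nirenberg argument [16]. The ticks that lie in at least $2Ai$ fast windows form a disjoint union of windows, and within each of these at most half of the ticks lie in $2A$ further ones. Hence, in each $J$-window, at most a fraction $2^{-\kappa}\le J^{-2}$ of the ticks lie in $J/64$ or more fast windows.

Call a $j$-window *lucky* if it is tame and the agent's $j$-digit lies in $[B/4,3B/4)$ after both of its $j$-rotations. Each such digit and each threshold is uniform conditional on everything before it. So distinct windows are lucky independently, each with probability at least $\frac14(1-64R/\Lambda)=\frac18$.

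Take a uniformly random tick of a given $J$-window. The events that it lies in the first epoch of a lucky $j$-window are independent over $j$, and each has probability at least $1/16$. Fewer than $J/32$ of them occur with probability $e^{-\Omega(J)}$. Apply Markov's inequality and a union bound over the $O(J\log n)$ $J$-windows. With probability $1-o(1)$, such ticks form at most a fraction $J^{-2}$ of every $J$-window.

It remains to see that a lucky window that is not fast confines an undisturbed agent. Each epoch starts with absolute offset at most $L_j/4$. Walking changes $\sigma$ times the offset by at most $L_j/32$ in completed periods, and by at most $L_j/16$ in the current period. Updates contribute at most $L_j/16$ by Lemma 11. The total is $13L_j/32$, so the agent never leaves its block. The rotation between the two epochs also preserves the block. ∎

Say that a target is *near* $w$ in tick $t$ if its position is within distance one of $w_t$. A poor sequence that comes near a target tends to meet it many more times, and so it cannot come near many targets.

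**Lemma 13.** *Fix regular public randomness and a poor sequence $w$. With probability at least $n^{-1/4}$, a given target is never near $w$.*

*Proof.* Whenever a $j$-rotation occurs, rotations of levels $1,\dots,j$ are performed in this order. They make the target's position modulo $L_j$ uniform and independent of its past. In particular, its position is uniform in every tick, and its trajectories in different phases are independent. It suffices to show that it comes near $w$ in a given phase with probability at most $1/2$.

Suppose that the target is near $w$ in a tick $s$ of the first epoch of a confining $j$-window. Condition on its trajectory up to $s$, and let $Q$ be the block that confines $w$. Unless the target is disturbed, its absolute offset stays at most $15L_j/32+2<L_j/2$ for the rest of the epoch, so it stays in $Q$. At the beginning of the second epoch, it is therefore at each position of $Q$ with probability at least $1/L_j-n^{-2}\ge1/(2L_j)$.

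Let $t$ be a tick of the second epoch, and let $\mathsf P$ be the target's transition matrix from the beginning of that epoch to tick $t$. A target can enter $Q$ during the epoch only through an update of a lower level. It then has absolute offset at least $L_j/2-\Lambda L_{j-1}$, which exceeds $13L_j/32+1+L_j/16$. By Lemma 11, it cannot reach $w_t$ unless it is disturbed. Since $\mathsf P$ is doubly stochastic,
$$\sum_{x\in Q}\mathsf P(x,w_t)=1-\sum_{x\notin Q}\mathsf P(x,w_t)\ge1-mn^{-2}\ge1/2.$$
Thus our target is at $w_t$ with probability at least $1/(4L_j)$. The second epoch contributes at least $R/4$ such coincidences in expectation.

If $s$ is exposed, this applies to at least $J/64$ levels. The corresponding second epochs are disjoint and lie in the same phase. So the first exposed tick at which the target is near $w$, if there is one, is followed by at least $RJ/256$ coincidences in expectation.

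A phase has $2RKm$ ticks, so the unconditional expected number of coincidences is $2RK$. The target is therefore near $w$ in some exposed tick with probability at most $512K/J\le1/4$. For the other ticks, a union bound gives $(2/J^2)\cdot2RKm\cdot(3/m)\le1/4$. ∎

The agent sees the targets and may adapt to them. There are so many targets that a union bound over all sequences removes this advantage.

**Theorem 14.** *There is a constant $c>0$ with the following property. For every live strategy, there is a connected temporal graph on $n$ vertices, with snapshots of maximum degree at most three, on which the strategy needs more than*
$$\frac{c\,n\log^{5/2}n}{(\log\log n)^2}$$
*time steps with probability $1-o(1)$.*

*Proof.* Fix regular public randomness. By Lemma 13 and the independence of the targets, a fixed poor sequence comes near all targets with probability at most $\exp(-n^{3/4}/2)$. There are at most $m^T=\exp(O(\sqrt n\log^4n))$ sequences. So, with probability $1-o(1)$, every poor sequence misses some target.

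By Lemmas 11 and 12, with probability $1-o(1)$ the public randomness is regular and the agent's own sequence is poor. In tick $t$ the agent can visit only targets within distance one of $w_t$. Hence some target is still unvisited after
$$\lambda T=\Theta(nRJ\log n)=\Theta\big(n\log^{5/2}n/(\log\log n)^2\big)$$
time steps. Averaging over the random construction gives a fixed temporal graph with the stated property. ∎

## 7 Conclusions & Future Work

Connected temporal graphs with snapshots of bounded degree can be explored in nearly linear time without any knowledge of the future. The optimal live exploration time is $n(\log n)^{5/2+o(1)}$. The upper bound also covers sparse underlying graphs and temporal graphs with few orbits.

Three questions remain. Our bounds differ by a factor of $O((\log\log n)^2)$, which one would like to remove. The lower bound relies on unpredictable jumps, so a clairvoyant agent may achieve a smaller exponent than $5/2$. Finally, it would be useful to attain the bound of Theorem 8 with polynomial computation per time step.
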